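# Power laws at the critical point of the Vertex Reinforced Jump Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vertex Reinforced Jump Process (VRJP) and the Edge Reinforced Random Walk (ERRW) on $\mathbb Z^d$, $d\ge3$, at the point $W_c$ which separates recurrence from transience. Both processes are governed by a positive martingale $\psi_n$, the partition function of a non-directed polymer. We prove that at $W_c$ the fractional moments of $\psi_n$ lie between two negative powers of $n$, and that the upper bound holds in the whole recurrent phase. It follows that the critical field is multifractal, that the critical walk reaches distance $n$ before returning to its origin with a probability lying between two negative powers of $n$, and that the order parameter vanishes at least as a power of $W-W_c$. The proof combines a gluing inequality for mean conductances with an entropy argument which shows that, if the decay is too slow, every long path is an efficient electrode.

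## 1. Introduction

### 1.1. The two reinforced processes

Let $(\mathsf W_e)$ be positive weights on the edges of $\mathbb Z^d$. The VRJP $(Y_t)$ jumps from $x$ to a neighbour $y$ at rate $\mathsf W_{xy}L_y(t)$, where $L_y(t)=1+\int_0^t\mathbf 1_{Y_s=y}\,ds$. We treat two models together, each with a parameter $W>0$:

- **(V)** $\mathsf W_e=W$ for every $e$.
- **(E)** The $\mathsf W_e$ are i.i.d. Gamma variables with shape $W$ and scale $1$. The successive positions then form the ERRW with initial weights $W$ [ST15, Theorem 1].

In model (E), $\mathbb P$ and $\mathbb E$ include the average over the weights. We write $|\cdot|$ for the sup norm, $\Lambda(x,r)=\{y:|y-x|\le r\}$ and $\Lambda_n=\Lambda(0,n)$.

### 1.2. The potential and the polymer martingale

Given the weights, [STZ17, SZ19] construct a $1$-dependent random potential $(\beta_x)$, whose law is recalled in Section 3. It defines the partition function
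$$\psi_n=\sum_{\sigma:\,0\to\Lambda_n^c}\ \prod_{i=0}^{|\sigma|-1}\frac{\mathsf W_{\sigma_i\sigma_{i+1}}}{\beta_{\sigma_i}},$$
where the sum is over nearest-neighbour paths from $0$ stopped on leaving $\Lambda_n$. This is a positive martingale of mean one. The walk is recurrent or transient according to whether its limit $\psi_\infty$ is zero or positive [SZ19]. In model (V), $\log\psi_n$ is the horospherical field at the origin of the $\mathbb H^{2|2}$ sigma model with wired boundary condition, a toy model of the Anderson transition [DSZ10, S26].

### 1.3. The phase transition

By Poudevigne's monotonicity theorem [P24], each model has a single critical point
$$W_c=\inf\{W:\ \mathbb P(\psi_\infty>0)>0\}.$$
For $d\ge3$ one has $0<W_c<\infty$ [DS10, DSZ10, ST15, ACK14, DST15].

Berger, Legrand, Poudevigne-Auboiron and Sabot [BLPS25] study the integrability of $\psi_n$ above $W_c$. They predict that $\psi_n\to0$ at $W_c$ and that the decay is exponential below $W_c$. The physics literature expects the critical point to be scale invariant and multifractal, meaning that $\mathbb E[\psi_n^q]$ behaves as a non-trivial power of $n$ [DFZ92, EM08]. This critical behaviour is the subject of the present paper.

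## 2. Statement of the results

From now on $d\ge3$, and all statements hold in both models.

### 2.1. Main results I: power laws at the critical point

**Theorem 2.1.** *There are constants $\delta,C>0$, depending only on $d$, such that for all $n\ge1$,*
$$\mathbb E[\psi_n\wedge1]\le Cn^{-\delta}\qquad\text{for every }W\le W_c,$$
$$\mathbb E[\psi_n\wedge1]\ge C^{-1}n^{-8(d-1)}\qquad\text{for }W=W_c.$$

In particular both walks are recurrent at $W_c$. More precisely, every moment other than $q=0,1$ has an anomalous exponent.

**Corollary 2.2.** *At $W=W_c$,*
$$C_q^{-1}n^{-8(d-1)}\le\mathbb E[\psi_n^q]\le C_q\,n^{-\delta\min(q,1-q)}\qquad(0<q<1),$$
$$\mathbb E[\psi_n^q]=\mathbb E[\psi_n^{1-q}]\ge C_q^{-1}n^{\delta(q-1)}\qquad(q>1).$$
*For every $W\le W_c$, almost surely $\psi_n\le n^{-\delta/3}$ for all large $n$.*

The next statement concerns the walk itself. Let $\pi_n$ be the probability that the VRJP, or the ERRW, started at $0$ leaves $\Lambda_n$ before its first return to $0$.

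**Corollary 2.3.** *Let $W\le W_c$.*

1. *There are $c,C>0$, depending on $d$ and $W$, such that $\pi_n\le Cn^{-c}$. If $W=W_c$, then also $\pi_n\ge cn^{-C}$.*
2. *On any finite connected subgraph of $\mathbb Z^d$ containing $0$ and $x\ne0$, the mixing field $e^{u_x}=\lim_t L_x(t)/L_0(t)$ of the process started at $0$ satisfies $\mathbb E[e^{u_x}\wedge1]\le C|x|^{-\delta}$.*

We also obtain one-sided bounds on the critical exponents of the transient phase.

**Corollary 2.4.** *Let $\alpha=2\delta/(2\delta+d)$. For $W_c<W\le W_c+1$ and $q>1$,*
$$\mathbb E[\psi_\infty\wedge1]\le C(W-W_c)^\alpha,\qquad \sup_n\mathbb E[\psi_n^q]\ge C_q^{-1}(W-W_c)^{-\alpha(q-1)}.$$

### 2.2. Main results II: a finite-size criterion

Let $\Gamma$ be a finite subgraph of $\mathbb Z^d$ and let $A,T$ be disjoint sets of vertices. The *effective weight* $w_\Gamma(A,T)$ is the partition function of the paths in $\Gamma$ from $A$ to $T$ with no interior vertex in $A\cup T$; see Section 4.1. We call $\mathcal Q_\Gamma(A,T)=\mathbb E[w_\Gamma(A,T)]$ the *mean conductance*.

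Fix $\ell=10d$ and $M=3\ell$. A *$\lambda$-arm from $x$* is a nearest-neighbour path in $\Lambda(x,\lambda)$ from $x$ to a point at distance $\lambda$ from $x$. An *orthant of size $r$* is an image of $\{r\}\times\{0,\dots,r\}^{d-1}$ under a symmetry of $\mathbb Z^d$ fixing $0$. There are $N_d=d2^d$ of them.

We say that $\mathcal M(\lambda,g)$ holds if, for every $\lambda$-arm $\gamma$ from $0$ and every orthant $O$ of size $\ell\lambda$,
$$\mathcal Q_{\Lambda_{2\ell\lambda}}\big(\gamma,\ O+\Lambda_{5\lambda}\big)\ge g.$$

**Theorem 2.5.** *There are constants $\delta_0,g_0>0$, depending only on $d$, such that for every $W>0$ the following are equivalent:*

1. $\mathbb P(\psi_\infty>0)>0$;
2. $\mathbb P(\psi_{M^n}\ge1)\ge e^{-\delta_0n}$ *for some $n\ge2$;*
3. $\mathcal M(\lambda,g_0)$ *holds for some integer $\lambda\ge1$.*

### 2.3. Comparison with earlier work

For $d=2$, polynomial decay of the mixing field was proved by Kozma and Peled [KP21] and by Sabot [S21], using deformations specific to the plane. For $d\ge3$, exponential decay is known for small $W$ [DS10, ACK14, CZ21]. These methods do not reach $W_c$.

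Two related models behave differently at criticality. On a regular tree, $\log\psi_n$ is of order $-n^{1/3}$ [R22], so Theorem 2.1 shows that the behaviour on the tree does not occur in any finite dimension. For directed polymers, weak disorder still holds at the critical temperature [JL24].

The plan of deducing a finite-size criterion from a gluing inequality comes from the work of Kozma and Nitzan on percolation [KN24]. Their conjectured inequality was proved in 2026; see [G26, BR26]. A polynomial one-arm bound for the three-dimensional critical Ising model appears in [I26]. No result of these papers is used here. Steering by orthants goes back to [GM90]. Section 5 uses a truncated second moment, as in multiplicative chaos, together with Pliss's selection of good scales. The lower bound in Theorem 2.1 adapts the fractional moment criterion of [ASFH01]. The observation that conditioning only increases the weights, so that monotonicity applies after a restart, underlies the renewal inequality of [BLPS25].

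### 2.4. What remains open

Below $W_c$ we obtain polynomial decay, not the exponential decay predicted in [BLPS25]. Our exponents are far from optimal, we do not show that exact exponents exist, and for $q\notin[0,1]$ we only have lower bounds.

### 2.5. Organisation of the rest of the paper

- Section 3 recalls the properties of the potential and of the process.
- Section 4 proves the gluing inequality.
- Sections 5 and 6 prove Theorem 2.5.
- Section 7 deduces Theorem 2.1 and its corollaries.

## 3. Preliminary material

### 3.1. The potential: restriction and conditioning

Let $U$ be finite, let $\mathsf W$ be a symmetric non-negative matrix on $U$, and let $\eta\in\mathbb R_+^U$. With $H=\beta-\mathsf W$, the measure
$$\nu_U^{\mathsf W,\eta}(d\beta)=\frac{\mathbf 1_{H>0}}{\sqrt{(2\pi)^{|U|}\det H}}\,e^{-\frac12\langle1,H1\rangle-\frac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle}\,d\beta\tag{3.1}$$
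is a probability [STZ17, LW20]. On a weighted graph, the potential is characterized as follows: for each finite $U$, the restriction $\beta_U$ has law (3.1) with $\eta_x=\sum_{y\notin U}\mathsf W_{xy}$.

A path $(\sigma_0,\dots,\sigma_k)$, $k\ge1$, has weight $\prod_{i=1}^k\mathsf W_{\sigma_{i-1}\sigma_i}\prod_{i=1}^{k-1}\beta_{\sigma_i}^{-1}$. We use the following notation, in which a set as an argument denotes a sum over that set.

- $F_U(x,y)$ is the total weight of the paths from $x$ to $y$ with interior in $U$.
- For $y\notin U$, $\Pi_U(x,y)=F_U(x,y)/\beta_x$ if $x\in U$, and $\Pi_U(x,y)=\mathbf 1_{x=y}$ if $x\notin U$.
- $\psi_U(x)=\Pi_U(x,U^c)$, so that $\psi_n=\psi_{\Lambda_n}(0)$.
- $G_U$ is the inverse of $H$ restricted to $U$, extended by zero.
- $\mathcal F_U$ is generated by $\beta_U$ and the weights of the edges touching $U$.

For $U\subset U'$, decomposing paths at their first and last visits to $U^c$ gives
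$$\psi_{U'}=\Pi_U\psi_{U'},\qquad G_{U'}-G_U=\Pi_UG_{U'}\Pi_U^{\top}.\tag{3.2}$$
In particular $G_{U'}-G_U$ is positive semi-definite and has non-negative entries.

**Lemma A** ([SZ19, Lemma 5 and Theorem 1], [LW20]). *If two sets are disjoint and not adjacent, their $\sigma$-fields $\mathcal F$ are independent. If $U\subset U'$, then given $\beta_U$ and the weights, $\beta_{U'\setminus U}$ has law $\nu^{\check{\mathsf W},\check\eta}$, where $\check{\mathsf W}_{xy}=F_U(x,y)$ and $\check\eta_x=F_U(x,U'^c)$. On $U'\setminus U$, the matrix $\check H=\beta-\check{\mathsf W}$ satisfies $\check H^{-1}=G_{U'}$ and $\check H^{-1}\check\eta=\psi_{U'}$. Moreover $\mathbb E[\psi_{U'}(x)\mid\mathcal F_U]=\psi_U(x)$.*

Let $\zeta\ge0$ be an $\mathcal F_U$-measurable vector on $U'\setminus U$ and let $t\ge0$. Since $\nu^{\check{\mathsf W},\check\eta+t\zeta}$ has mass one, we obtain the known identity
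$$\mathbb E\Big[e^{-t\langle\zeta,\psi_{U'}\rangle-\frac{t^2}2\langle\zeta,G_{U'}\zeta\rangle}\,\Big|\,\mathcal F_U\Big]=e^{-t\langle\zeta,1\rangle}.\tag{3.3}$$
It also holds given all the weights. Taking $\zeta=\Pi_U(x,\cdot)$ and using (3.2),
$$\mathbb E\Big[e^{-t\psi_{U'}(x)-\frac{t^2}2(G_{U'}-G_U)(x,x)}\,\Big|\,\mathcal F_U\Big]=e^{-t\psi_U(x)}.\tag{3.4}$$

If $Y,V\ge0$ satisfy $\mathbb E[e^{-tY-t^2V/2}]=e^{-t}$ for all $t\ge0$, the choice $t=v^{-1/2}$ gives
$$\mathbb P(V\ge v)\le3v^{-1/2}.\tag{3.5}$$

Finally, let $x\in U$ and $w=F_{U\setminus\{x\}}(x,U^c)$. By Lemma A, given $w$, the variable $\psi_U(x)$ has the inverse Gaussian law $\mathrm{IG}(1,w)$, with density $\sqrt{w/2\pi z^3}\,e^{-w(z-1)^2/2z}$. For $Z\sim\mathrm{IG}(1,w)$ one has
$$\mathbb E[Zf(Z)]=\mathbb E[f(1/Z)],\qquad \mathbb E[Z\wedge1]=2\,\mathbb P(Z\ge1)\asymp\sqrt w\wedge1.\tag{3.6}$$
Hence
$$p_n:=\mathbb P(\psi_n\ge1)=\tfrac12\mathbb E[\psi_n\wedge1],$$
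and this quantity is non-increasing in $n$.

### 3.2. Relation with the VRJP

Let $\Gamma$ be a finite connected graph and $\partial$ a non-empty set of vertices, called the root. Glue $\partial$ into one vertex and start the VRJP there. We keep all edges and record which oriented edge is used at each jump. An oriented loop $e$ at the root is crossed at rate $\mathsf W_eL_\partial$, which does not affect the motion. Put
$$\psi=\psi_{\Gamma\setminus\partial},\qquad c_{xy}=\mathsf W_{xy}\psi(x)\psi(y).$$

**Theorem B** ([ST15, Theorem 2], [STZ17, Theorem 3]). *In the time scale $\sum_x(L_x^2-1)$, the VRJP is the mixture over $\psi$ of the Markov jump processes with rates $\frac12\mathsf W_{xy}\psi(y)/\psi(x)$.*

In particular $\psi(x)=\lim_tL_x(t)/L_\partial(t)$. Let $\mathcal C(A,S)$ be the effective conductance between two disjoint sets in the network $c$. Given the weights and $\psi$, the excursions from the root form a Poisson process in the clock $L_\partial^2-1$. If $A\subset\partial\subset A\cup S$, the excursions which start from $A$ and visit $S$ have rate $\frac12\mathcal C(A,S)$.

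**Lemma 3.1** (Restart). *Let $\tau$ be a stopping time of the trajectory at which the walk is at the root. Put $\theta=L(\tau)$ and $\mathsf W'_{xy}=\mathsf W_{xy}\theta_x\theta_y$. Given the trajectory up to $\tau$:*

1. *$\mathsf W'$ stochastically dominates an unconditioned copy of $\mathsf W$;*
2. *given also $\mathsf W'$, the future is a time change of the VRJP with weights $\mathsf W'$ and local times $L/\theta$, and $\theta_\partial^2c$ has the law of the network associated with $\mathsf W'$ and the root $\partial$.*

*Proof.* Slow the clock by a factor $\theta_x$ while the walk is at $x$. The jump rate becomes $\mathsf W'_{xy}L_y/\theta_y$. The mixing field of the new process is $\psi'(x)=\psi(x)\theta_\partial/\theta_x$, which proves 2.

In model (V), point 1 holds because $\theta\ge1$. In model (E), the likelihood of the trajectory depends on $\mathsf W$ through $\prod_e\mathsf W_e^{N_e}e^{-\mathsf W_e(\theta_x\theta_y-1)}$, where $N_e$ is the number of crossings of $e=\{x,y\}$. So the $\mathsf W'_e$ are independent Gamma variables with shapes $W+N_e$ and scale $1$. ∎

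### 3.3. Convex monotonicity

**Theorem C** ([P24, Theorem 6]; see [BLPS25, §3.3]). *On a finite graph, let $\mathsf W^-\le\mathsf W^+$ be deterministic weights and let $x$ be connected to the root for $\mathsf W^-$. Then $\mathbb E^{\mathsf W^+}[f(\psi(x))]\le\mathbb E^{\mathsf W^-}[f(\psi(x))]$ for every convex $f\ge0$.*

## 4. Mean conductances and a gluing inequality

### 4.1. Monotonicity and concentration

In this section graphs are finite subgraphs of $\mathbb Z^d$, and sets are intersected with the graph under consideration. Components that do not meet the sets involved are discarded. Define
$$w_\Gamma(A,T)=F_{\Gamma\setminus(A\cup T)}(A,T),\qquad\mathcal Q_\Gamma=\mathbb E[w_\Gamma],\qquad\mathcal R_\Gamma=1/\mathcal Q_\Gamma,$$
with $w=\infty$ and $\mathcal R=0$ if $A$ meets $T$. For disjoint sets $\mathcal Q$ is finite, since it is at most the mean total weight of the edges leaving $A$.

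**Lemma 4.1.** *Fix the weights. Let $A,S$ be disjoint with $A\subset\partial\subset A\cup S$. For $t\ge0$,*
$$\mathbb E\big[e^{-(t+t^2/2)\,\mathcal C(A,S)}\big]\le\mathbb E\big[e^{-t\,w(A,S)}\big].$$
*If $\partial=A$ there is equality, and both sides equal the probability that the VRJP has not hit $S$ when $L_A$ reaches $1+t$.*

*Proof.* Let $U=\Gamma\setminus(A\cup S)$ and $\zeta(y)=F_U(A,y)$ for $y\in S$. Off the root, the walk in the network $c$ has transition probabilities $\mathsf W_{xy}\psi(y)/(\beta_x\psi(x))$. Summing over paths gives
$$\mathcal C(A,S)=\langle\zeta,\psi\rangle,\qquad w(A,S)=\langle\zeta,1\rangle.$$
Apply Lemma A with $U'=\Gamma\setminus\partial$. The restriction $\zeta'$ of $\zeta$ to $S\setminus\partial$ satisfies $\zeta'\le\check\eta$. Therefore $\langle\zeta',G_{U'}\zeta'\rangle\le\langle\zeta',\psi\rangle$, with equality if $\partial=A$. Now use (3.3), and $\psi=1$ on $S\cap\partial$. The last assertion follows from the Poisson description of the excursions, since $\frac12((1+t)^2-1)=t+t^2/2$. ∎

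**Lemma 4.2.** *For $t>0$, the quantity $\mathbb E[e^{-t\,w_\Gamma(A,T)}]$ is non-increasing in the weights, in $\Gamma$, in $A$ and in $T$. Consequently $\mathcal Q$ is non-decreasing in all of these. If $\Gamma_1,\dots,\Gamma_k$ are vertex-disjoint subgraphs of $\Gamma$, then*
$$\mathcal Q_\Gamma(A,T)\ge\sum_i\mathcal Q_{\Gamma_i}(A,T).\tag{4.1}$$

*Proof.* Monotonicity in $T$ follows from the hitting interpretation in Lemma 4.1, and monotonicity in $A$ from the symmetry of $w$.

For the weights, glue $A$ into a vertex $a$, take $T$ as the root, and add an edge of weight $\kappa\ge1$ between them. Given $w=w(A,T)$, the law of $\psi(a)$ is $\mathrm{IG}(1,\kappa+w)$. Choose $z_0>1$ with $(z_0-1)^2/2z_0=t$, and let $J(y)$ be the mean of $(Z-z_0)_+$ for $Z\sim\mathrm{IG}(1,y)$. By Theorem C, $\mathbb E[J(\kappa+w)]$ is non-increasing in the weights. The explicit density gives
$$\frac{J(\kappa+w)}{J(\kappa)}=\sqrt{1+w/\kappa}\int_{z_0}^\infty e^{-w(z-1)^2/2z}\,m_\kappa(dz),$$
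where the probability measures $m_\kappa$ converge to $\delta_{z_0}$ as $\kappa\to\infty$. This ratio is bounded by $\sqrt{1+w}\,e^{-tw}$ and tends to $e^{-tw}$. Dominated convergence gives the claim.

Passing to a subgraph amounts to setting weights to zero. Letting $t\downarrow0$ gives the monotonicity of $\mathcal Q$. For (4.1), delete the edges lying in no $\Gamma_i$; then $w$ is the sum of the $w_{\Gamma_i}$. ∎

The next lemma shows that a large mean conductance is also typical.

**Lemma 4.3.** *For disjoint $A,T$ and $t\ge0$, we have $\mathbb E[e^{-t\,w(A,T)}]\le(1+t)^{-\mathcal Q(A,T)}$.*

*Proof.* Call the left side $Z(t)$. Run the VRJP with root $A$ and restart it when $L_A$ reaches $1+s$. Lemmas 3.1, 4.1 and 4.2 give
$$Z\big((1+s)(1+t)-1\big)\le Z(s)Z(t).$$
Hence $Z(t)\le Z((1+t)^{1/k}-1)^k$. Let $k\to\infty$ and use $Z(s)=1-s\mathcal Q+o(s)$. ∎

Combine Lemmas 4.1 and 4.3 with Markov's inequality at $t=\varepsilon/2$. If $A\subset\partial\subset A\cup S$ and $\mathcal Q(A,S)\ge g$, then
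$$\mathbb P\big(\mathcal C(A,S)\le(1-\varepsilon)g\big)\le e^{-\varepsilon^2g/4},\qquad0<\varepsilon<1.\tag{4.2}$$
By Lemma 4.2, this bound remains valid for the network built from weights that stochastically dominate the original ones.

### 4.2. The gluing inequality

**Proposition 4.4.** *For $\varepsilon>0$ and $m\ge1$ there is $r_0(\varepsilon,m)>0$ with the following property. Let $A,T,\Sigma_1,\dots,\Sigma_m\subset\Gamma$ with $A$ connected, and let $r_1,r_2\le r_0$. Suppose that*

- *$\mathcal R_\Gamma(A,\Sigma_i)\le r_1$ for every $i$;*
- *$\mathcal R_\Gamma(S,T)\le r_2$ for every connected set $S\supset A$ which meets all the $\Sigma_i$.*

*Then $\mathcal R_\Gamma(A,T)\le(1+\varepsilon)(mr_1+r_2)$.*

In the second hypothesis the whole of $S$ is an electrode, although no weights have been added along $S$.

*Proof.* We may assume that $r_1,r_2>0$, that $\Gamma$ is connected, and that $A$ misses $T$. Sets $\Sigma_i$ which meet $A$ can be dropped, and if none remains we take $S=A$. Fix $\varepsilon\in(0,\frac14)$. Below, $o(1)$ tends to $0$ with $\max(r_1,r_2)$, at a rate depending only on $\varepsilon$ and $m$.

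Take the root $\partial=A\cup T$, so that $w:=w(A,T)=\mathcal C(A,T)$. Put $\mathcal C_i=\mathcal C(A,\Sigma_i\cup T)$. By (4.2), the event
$$\mathcal A_1=\{\mathcal C_i\ge(1-\varepsilon)/r_1\text{ for all }i\}$$
has probability $1-o(1)$.

*Construction of an electrode.* Let $e_i$ be the first excursion which starts from $A$ and visits $\Sigma_i\cup T$. Let $\tau$ be the time at which the last of $e_1,\dots,e_m$ ends, and put $S=A\cup\bigcup_ie_i$. This set is connected, and it meets either $T$ or all the $\Sigma_i$.

Given $c$, the variable $L_\partial(\tau)^2-1$ is the maximum of $m$ exponential variables with rates $\mathcal C_i/2$. So $L_\partial(\tau)^2\le1+\varepsilon$ with probability $1-o(1)$.

Condition on the trajectory up to $\tau$, and suppose that $S\cap T=\emptyset$. Then $\mathcal Q(S,T)\ge1/r_2$ and $T\subset\partial\subset T\cup S$. By Lemma 3.1, the bound (4.2) applies to $L_\partial(\tau)^2\,\mathcal C(T,S)$. We conclude that
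$$\mathcal A_2=\{S\cap T=\emptyset,\ \mathcal C(T,S)\le(1-2\varepsilon)/r_2\}\quad\text{has probability }o(1).$$

*A level set of the voltage.* Let $h(x)$ be the probability that the walk in the network $c$, started at $x$, hits $A$ before $T$. Put
$$u=\frac{r_2}{mr_1+r_2},\qquad U=\{h\le u\}\supset T.$$
An excursion from $A$ which reaches $U$ ends in $T$ with probability at least $1-u$. If $S\cap U=\emptyset$, an excursion from $T$ which reaches $S$ ends in $A$ with probability at least $u$. Hence
$$\mathcal C(A,U)\le\frac w{1-u},\qquad\text{and}\qquad\mathcal C(T,S)\le\frac wu\ \text{ if }S\cap U=\emptyset.\tag{4.3}$$

Let $\mathcal B=\{w\le(1-2\varepsilon)/(mr_1+r_2)\}$. Given $c$, the excursion $e_i$ visits $U$ with probability at most $\mathcal C(A,U)/\mathcal C_i$. On $\mathcal B\cap\mathcal A_1$, this is at most $\frac{1-2\varepsilon}{m(1-\varepsilon)}$ by (4.3). So, on this event, $S$ avoids $U$ with conditional probability at least $\varepsilon$. When it does, (4.3) shows that $\mathcal A_2$ occurs.

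It follows that $\varepsilon\,\mathbb P(\mathcal B\cap\mathcal A_1)\le\mathbb P(\mathcal A_2)$, and therefore $\mathbb P(\mathcal B)=o(1)$. Thus $\mathcal Q(A,T)\ge(1-o(1))(1-2\varepsilon)/(mr_1+r_2)$. As $\varepsilon$ was arbitrary, the proposition follows. ∎

## 5. Proof of Theorem 2.5: from slow decay to conducting arms

If $\mathbb P(\psi_\infty>0)>0$, then $p_n\ge\frac12\mathbb E[\psi_\infty\wedge1]>0$ for all $n$, so 1 implies 2. The following proposition shows that 2 implies 3.

**Proposition 5.1.** *For every $g>0$ there is $\delta_0=\delta_0(d,g)\in(0,1]$ such that, if $p_{M^n}\ge e^{-\delta_0n}$ for some $n\ge2$, then $\mathcal M(M^k,g)$ holds for some $k\in\{1,\dots,n-1\}$.*

The idea is that conditioning on $\psi_{M^n}\ge1$ costs little entropy per scale. An arm has so many points that some of them see an environment resembling the conditioned one, and together these points carry a large current.

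### 5.1. Step 1. Choice of a scale

Put $B_0=\emptyset$ and $B_j=\Lambda_{M^j}$ for $j\ge1$. Define
$$\mathcal F_j=\mathcal F_{B_j},\qquad X_j=\psi_{B_j}(0),\qquad G_j=G_{B_j}(0,0),\qquad V_j=\frac{G_j-G_{j-1}}{X_{j-1}^2}.$$
Let $\mathbb Q=\mathbb P(\,\cdot\mid X_n\ge1)$, and let $\phi_j$ be its density on $\mathcal F_j$. Thus $X_0=\phi_0=1$ and $G_0=0$. On $\{\phi_j>0\}$ set
$$\xi_j=\Big|\log\frac{\phi_j}{\phi_{j-1}}\Big|+\Big|\log\frac{X_j}{X_{j-1}}\Big|+\log(1+V_j).$$

**Lemma 5.2.** *There is a universal constant $C$ such that $\mathbb E_{\mathbb Q}\sum_{j=1}^n\xi_j\le Cn\,\delta_0^{1/4}$.*

*Proof.* Let $\tilde{\mathbb P}=X_n\mathbb P$. The density of $\mathbb Q$ is at most $e^{\delta_0n}$ with respect to both $\mathbb P$ and $\tilde{\mathbb P}$. Let $P,\tilde P,Q$ be the three laws on $\mathcal F_j$, conditioned on $\mathcal F_{j-1}$. Let $h_j$ be the sum of the relative entropies of $Q$ with respect to $P$ and to $\tilde P$. By the chain rule,
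$$\mathbb E_{\mathbb Q}\sum_jh_j\le2\delta_0n.$$

Pinsker's inequality bounds the total variation distance from $Q$ to either law by $\sqrt{h_j/2}$. It also gives $E_Q|\log\frac{dQ}{dP}|\le h_j+\sqrt{2h_j}$, and the same bound for $\tilde P$. Now $dQ/dP=\phi_j/\phi_{j-1}$ and $Y:=d\tilde P/dP=X_j/X_{j-1}$. So the first two terms of $\xi_j$ have $Q$-mean at most $3(h_j+\sqrt{2h_j})$, and $E_P|Y-1|\le3\sqrt{h_j}$.

By (3.4), $E_P[e^{-tY-t^2V_j/2}]=e^{-t}$ for all $t\ge0$. At $t=1$ this yields
$$e^{-1}E_P[1-e^{-V_j/2}]=E_P[(e^{-Y}-e^{-1})e^{-V_j/2}]\le E_P|Y-1|.$$
Hence $E_P[V_j\wedge1]\le C\sqrt{h_j}$. By (3.5), $E_P[V_j^{1/4}]\le C$. Therefore
$$E_P[(1+V_j)^{1/8}]-1\le E_P[V_j\wedge1]+E_P[V_j^{1/4}]^{1/2}P(V_j>1)^{1/2}\le Ch_j^{1/4}.$$
The entropy inequality then gives $\frac18E_Q\log(1+V_j)\le h_j+Ch_j^{1/4}$. Altogether $E_Q\xi_j\le C(h_j+h_j^{1/4})$, and Jensen's inequality concludes the proof. ∎

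Fix $\varepsilon\in(0,\frac15]$, to be chosen at the end, and define
$$\mathcal E_k=\Big\{\phi_k>0\ \text{ and }\sum_{i=j+1}^k\xi_i\le\varepsilon(k-j)\text{ for all }0\le j<k\Big\}\in\mathcal F_k.$$
Under $\mathbb Q$, the number of $k\le n$ for which $\mathcal E_k$ fails is at most $\varepsilon^{-1}\sum_i\xi_i$. Indeed, start from the largest such $k$, remove an interval $(j,k]$ violating the inequality, and repeat; the removed intervals are disjoint and cover all these indices.

By Lemma 5.2, if $\delta_0$ is small enough in terms of $\varepsilon$ and $d$, there is $k\in\{1,\dots,n-1\}$ such that
$$\mathbb Q(\mathcal E_k^c)+\frac3\varepsilon\,\mathbb E_{\mathbb Q}\xi_{k+1}\le\frac1{2N_d}.\tag{5.1}$$
We fix this $k$ and put $\lambda=M^k$. An argument $x$, as in $B_j(x)$, $X_j(x)$ or $\mathcal E_k(x)$, denotes the translate by $x$.

### 5.2. Step 2. A variational lower bound

Fix a $\lambda$-arm $\gamma$ from $0$ and an orthant $O$ of size $\ell\lambda$. Put
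$$T=O+\Lambda_{5\lambda},\qquad D=\Lambda_{2\ell\lambda-1}\setminus T,\qquad\psi^T(x)=\Pi_D(x,T).$$
For $x\in\gamma$ we have $B_k(x)\subset D\subset B_{k+1}(x)$.

**Lemma 5.3.** *For every random $f\ge0$ supported on $\gamma$,*
$$\big(\mathbb E\langle f,\psi^T\rangle\big)^2\le\mathcal Q_{\Lambda_{2\ell\lambda}}(\gamma,T)\ \mathbb E\langle f,G_Df\rangle.$$

*Proof.* Apply Lemma A with $U=D\setminus\gamma$ and $U'=D$, and let $\zeta(x)=F_U(x,T)$ for $x\in\gamma$. Then $\zeta\le\check\eta$ and $\psi^T=\check H^{-1}\zeta$ on $\gamma$.

Let $v=\check H^{-1}f$. Since $\check H\psi_D=\check\eta$, the ground state transformation gives
$$\langle f,G_Df\rangle=\langle v,\check Hv\rangle\ge\sum_{x\in\gamma}\check\eta(x)\frac{v(x)^2}{\psi_D(x)}.$$
By the Cauchy–Schwarz inequality,
$$\langle f,\psi^T\rangle=\langle v,\zeta\rangle\le\langle\zeta,\psi_D\rangle^{1/2}\langle f,G_Df\rangle^{1/2}.$$
Moreover $\mathbb E\langle\zeta,\psi_D\rangle=\mathbb E\langle\zeta,1\rangle\le\mathcal Q_{\Lambda_{2\ell\lambda}}(\gamma,T)$. This holds because $\langle\zeta,1\rangle$ counts only some of the paths in $w(\gamma,T)$, and $\beta_U$ has the same law in the box as in $\mathbb Z^d$. Take expectations and apply Cauchy–Schwarz again. ∎

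Some coordinate takes at least $\lambda$ distinct values along $\gamma$. Let $\mu$ be the uniform measure on $\lambda$ points of $\gamma$ at which this coordinate takes distinct values. We choose
$$f(x)=\mu(x)\frac{\phi_k(x)}{X_k(x)}\mathbf 1_{\mathcal E_k(x)}\mathbf 1_{\mathcal E'(x)},\qquad\mathcal E'(x)=\{G_D(x,x)-G_k(x)\le\varepsilon X_k(x)^2\}.$$

### 5.3. Step 3. The first moment

Fix $x\in\gamma$, and write $\rho=\phi_k(x)/X_k(x)$ and $B=\Lambda(x,\ell\lambda-1)$. By the martingale property, $\mathbb E[\rho\,\psi_B(x)]=1$. The orthants centred at $x$ cover the outer boundary of $B$, and $\mathbb Q$ is invariant under the symmetries fixing $0$. Hence
$$\mathbb E[\rho\,\Pi_B(x,x+O)]\ge1/N_d.$$

Let $U=B\setminus T$, so that $B_k(x)\subset U\subset D$. Since $x+O\subset T$, decomposing at the first exit from $U$ gives
$$\Pi_B(x,x+O)\le\sum_{y\in T}\Pi_U(x,y)\psi_B(y).$$
Given $\mathcal F_U$, the right side has mean $\Pi_U(x,T)$, which is at most $\psi^T(x)$. Thus $\mathbb E[\rho\,\psi^T(x)]\ge1/N_d$.

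We now restore the two indicators, using $\psi^T\le\psi_D$. First,
$$\mathbb E[\rho\,\psi_D(x)\mathbf 1_{\mathcal E_k(x)^c}]=\mathbb Q(\mathcal E_k^c).$$
Second, the event $\mathcal E'(x)^c$ belongs to $\mathcal F_D$ and implies $V_{k+1}(x)>\varepsilon$. Therefore
$$\mathbb E[\rho\,\psi_D(x)\mathbf 1_{\mathcal E'(x)^c}]\le\hat{\mathbb Q}(V_{k+1}>\varepsilon),$$
where $\hat{\mathbb Q}$ is the probability with density $\phi_kX_{k+1}/X_k$ on $\mathcal F_{k+1}$. Its total variation distance to $\mathbb Q$ on $\mathcal F_{k+1}$ is
$$\mathbb E_{\mathbb Q}\Big(1-\frac{\phi_kX_{k+1}}{X_k\phi_{k+1}}\Big)_+\le\mathbb E_{\mathbb Q}\xi_{k+1}.$$
By Markov's inequality, $\mathbb Q(V_{k+1}>\varepsilon)\le\frac2\varepsilon\mathbb E_{\mathbb Q}\xi_{k+1}$. Using (5.1), we conclude that
$$\mathbb E\langle f,\psi^T\rangle\ge\frac1{2N_d}.\tag{5.2}$$

### 5.4. Step 4. The energy

For $x,y\in\gamma$, let $j$ be the largest integer such that $j=0$ or $|x-y|\ge2M^j+2$. Then $j<k$, and we put $i=k-j$. The boxes $B_j(x)$ and $B_j(y)$ are disjoint and not adjacent. So $\phi_j(x)$ and $\phi_j(y)$ are independent. Applying (3.2) to the union of these boxes also gives
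$$G_D(x,y)^2\le\big(G_D(x,x)-G_j(x)\big)\big(G_D(y,y)-G_j(y)\big).$$

On $\mathcal E_k$ we have $\phi_k\le e^{\varepsilon i}\phi_j$, and $X_r\le e^{\varepsilon i}X_k$ for $j\le r\le k$, and $\sum_{r=j+1}^kV_r\le e^{\varepsilon i}-1$. Hence, on $\mathcal E_k(x)\cap\mathcal E'(x)$,
$$G_D(x,x)-G_j(x)\le\big(\varepsilon+e^{2\varepsilon i}(e^{\varepsilon i}-1)\big)X_k(x)^2\le2\varepsilon i\,e^{3\varepsilon i}X_k(x)^2.$$
It follows that
$$\mathbb E[f(x)f(y)G_D(x,y)]\le2\varepsilon i\,e^{5\varepsilon i}\mu(x)\mu(y).$$

The pairs with a given $j$ satisfy $|x-y|\le2M^{j+1}+1$, so their $\mu\otimes\mu$-measure is at most $5M^{1-i}$. Since $5\varepsilon\le1$ and $M\ge90$,
$$\mathbb E\langle f,G_Df\rangle\le10M\varepsilon\sum_{i\ge1}i\,(e/M)^i\le30\varepsilon.$$
With (5.2) and Lemma 5.3, this gives $\mathcal Q_{\Lambda_{2\ell\lambda}}(\gamma,T)\ge1/(120N_d^2\varepsilon)$. Choosing $\varepsilon$ small in terms of $g$ and $d$ proves Proposition 5.1. ∎

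## 6. Proof of Theorem 2.5: from conducting arms to transience

We show that 3 implies 1. Put $b=8d^2\ell$ and $b'=b+2\ell$. At scale $\lambda$, let $\mathsf B(z)$ be the Euclidean ball of centre $z$ and radius $b\lambda$, and write $\|\cdot\|$ for the Euclidean norm. We repeatedly use that a connected set containing $x$ and a point at distance at least $\lambda$ from $x$ contains a $\lambda$-arm from $x$.

### 6.1. Step 1. Resistances in series

**Lemma 6.1.** *For each $N$ there is $g_1(N)$ such that the following holds if $\mathcal M(\lambda,g)$ holds with $g\ge g_1(N)$. Let $z_0,\dots,z_N\in\mathbb Z^d$ satisfy $\|z_{i+1}-z_i\|\le\lambda$, and let $\Gamma=\bigcup_i\Lambda(z_i,b'\lambda)$. Then every $\lambda$-arm $\gamma$ from a point of $\mathsf B(z_0)$ satisfies*
$$\mathcal R_\Gamma(\gamma,\mathsf B(z_N))\le2N/g.$$

*Proof.* Let $R_i$ be the supremum of $\mathcal R_\Gamma(\gamma,\mathsf B(z_N))$ over the arms from points of $\mathsf B(z_i)$, so that $R_N=0$. Consider an arm $\gamma$ from $x\in\mathsf B(z_i)$. If $x\in\mathsf B(z_{i+1})$, its resistance is at most $R_{i+1}$.

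Otherwise $y=z_{i+1}-x$ satisfies $b\lambda<\|y\|\le(b+1)\lambda$. Choose the orthant $O$ whose face is normal to a largest coordinate of $y$ and whose signs agree with those of $y$. For $v\in O+\Lambda_{5\lambda}$,
$$\langle y,v\rangle\ge(\ell-5d)\lambda|y|\ge\frac{\ell\lambda\|y\|}{2\sqrt d},\qquad\|v\|^2\le4d\ell^2\lambda^2\le\frac{\ell\lambda\|y\|}{2\sqrt d}.$$
So $\|y-v\|\le\|y\|-\lambda$, which means that $\Sigma=x+O+\Lambda_{5\lambda}$ is contained in $\mathsf B(z_{i+1})$.

Since $\Lambda(x,2\ell\lambda)\subset\Gamma$, we have $\mathcal R_\Gamma(\gamma,\Sigma)\le1/g$. Every connected set containing $\gamma$ and meeting $\Sigma$ contains an arm from a point of $\mathsf B(z_{i+1})$. For $g$ large, Proposition 4.4 gives, by downward induction,
$$R_i\le\Big(1+\frac1{2N}\Big)\Big(\frac1g+R_{i+1}\Big).$$
Hence $R_0\le2N/g$. ∎

### 6.2. Step 2. Gaining a factor two

This is the only step of the proof of Theorem 2.5 that needs $d\ge3$.

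**Lemma 6.2.** *There are $K$ and $g_2$, depending only on $d$, such that $\mathcal M(\lambda,g)$ with $g\ge g_2$ implies $\mathcal M(K\lambda,2g)$.*

*Proof.* Put
$$m=60\ell b',\qquad K=b'm^3,\qquad\lambda'=K\lambda,\qquad s=3b'\lambda.$$
Note that $ms+b'\lambda\le\lambda'$.

Let $\gamma$ be a $\lambda'$-arm from $0$. By symmetry, we may assume that its endpoint has first coordinate $\lambda'$. Every orthant contains the centre of its face. So it suffices to treat the targets $T=\Lambda(\pm\ell\lambda'e_j,5\lambda')$, and by symmetry only $j\in\{1,2\}$.

For each $h\in s\mathbb Z\cap[0,\lambda']$ choose $x^h\in\gamma$ with first coordinate $h$, and a $\lambda$-arm $\gamma_h\subset\gamma$ from $x^h$. There are at least $K/3b'$ values of $h$. Draw a polygonal line $\varpi_h$ from $x^h$ as follows.

- If $j=2$, go parallel to $e_2$ until $x_2=\pm\ell\lambda'$.
- If $j=1$, go parallel to $e_2$ until $x_2=3\lambda'\mp h$, then parallel to $e_1$ until $x_1=\pm\ell\lambda'$.

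The projections of these lines on the first two coordinates are at mutual distance at least $s$. Each line can be followed in $2\ell K$ steps of length at most $\lambda$.

Let $\Gamma_h$ be the $b'\lambda$-neighbourhood of $\varpi_h+[0,ms]e_3$. The graphs $\Gamma_h$ are disjoint and contained in $\Lambda_{2\ell\lambda'}$. Each $\Gamma_h$ contains $m$ disjoint *lanes*, namely the $b'\lambda$-neighbourhoods of $\varpi_h+ise_3$ for $1\le i\le m$. The ball $\mathsf B$ at the end of each lane is contained in $T$.

Let $\Sigma_i=\mathsf B(x^h+ise_3)$ be the ball at the start of lane $i$. Applying Lemma 6.1 along $e_3$ gives
$$\mathcal R_{\Gamma_h}(\gamma_h,\Sigma_i)\le6b'm/g.$$
A connected set $S\supset\gamma_h$ which meets all the $\Sigma_i$ contains an arm at the start of every lane. By Lemma 6.1 in each lane and by (4.1),
$$\mathcal R_{\Gamma_h}(S,T)\le\frac{4\ell K}{mg}.$$
For $g$ large, Proposition 4.4 with $\varepsilon=1$ now yields
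$$\mathcal R_{\Gamma_h}(\gamma_h,T)\le\frac2g\Big(6b'm^2+\frac{4\ell K}m\Big)\le\frac{10\ell K}{mg}.$$
Summing over $h$ with (4.1),
$$\mathcal Q_{\Lambda_{2\ell\lambda'}}(\gamma,T)\ge\frac K{3b'}\cdot\frac{mg}{10\ell K}=2g.\qquad∎$$

### 6.3. Step 3. Conclusion

Suppose that $\mathcal M(\lambda,g_0)$ holds, where $g_0$ is large enough in terms of $d$. By Lemma 6.2, $\mathcal M(\lambda_j,2^jg_0)$ holds for all $j\ge0$, where $\lambda_j=K^j\lambda$.

Fix $L>\lambda$, a sufficiently large box $\Gamma$, and $T=\Gamma\setminus\Lambda_L$. Let $R_j$ be the supremum of $\mathcal R_\Gamma(\gamma,T)$ over the $\lambda_j$-arms from $0$. Then $R_j=0$ as soon as $\lambda_j>L$.

By Lemma 6.1 at scale $\lambda_j$, the resistance from a $\lambda_j$-arm to $\mathsf B((K+b)\lambda_je_1)$ is at most $2(K+b)/(2^jg_0)$. A connected set which contains $0$ and meets this ball contains a $\lambda_{j+1}$-arm from $0$. By Proposition 4.4 and downward induction,
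$$R_j\le\frac32\Big(\frac{2(K+b)}{2^jg_0}+R_{j+1}\Big)\le\frac{12(K+b)}{2^jg_0}.$$

Fix a $\lambda$-arm $\gamma$ from $0$. For $g_0$ large we get $\mathcal Q_\Gamma(\gamma,T)\ge3$, uniformly in $L$. Lemma 4.3 with $t=1$ then gives $\mathbb P(w_\Gamma(\gamma,T)\ge1)\ge\frac12$. On the other hand,
$$w_\Gamma(\gamma,T)=F_{\Lambda_L\setminus\gamma}(\gamma,\Lambda_L^c)\le\sum_{x\in\gamma}\beta_x\psi_{\Lambda_L}(x).$$
Letting $L\to\infty$, we find that $\lim_L\psi_{\Lambda_L}(x)$ is positive with positive probability for some $x\in\gamma$. This limit does not depend on the exhaustion [SZ19, Theorem 1], so it has the law of $\psi_\infty$. Thus 3 implies 1. Taking $\delta_0=\delta_0(d,g_0)$ from Proposition 5.1 completes the proof of Theorem 2.5. ∎

## 7. Proof of Theorem 2.1 and of its corollaries

### 7.1. Two elementary estimates

By (3.6), $\mathbb E[\psi_n\wedge1]=2p_n$ and $\mathbb E[\psi_n\mathbf 1_{\psi_n\ge1}]=1-p_n\ge\frac12$. Hölder's inequality gives
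$$p_n\le\mathbb E[\psi_n^q]\le(2p_n)^q+p_n^{1-q}\quad(0<q<1),\qquad\mathbb E[\psi_n^q]\ge2^{-q}p_n^{1-q}\quad(q>1).\tag{7.1}$$

Next, for $W,W'$ in a compact subset of $(0,\infty)$,
$$|p_n(W)-p_n(W')|\le Cn^{d/2}|W-W'|.\tag{7.2}$$
In model (V), $\psi_n$ is a function of $\hat\beta=\beta_{\Lambda_n}/W$ which does not involve $W$. By (3.1), the density of $\hat\beta$ has the form $W^{N/2}e^{-WS(\hat\beta)}\varrho(\hat\beta)$, where $N=|\Lambda_n|$ and $S,\varrho$ do not depend on $W$. The Hellinger affinity between the two laws is therefore
$$\Big(\frac{2\sqrt{WW'}}{W+W'}\Big)^{N/2}\ge1-CN(W-W')^2.$$
In model (E), the conditional law of $\psi_n$ depends on at most $2dN$ weights, and two Gamma laws have affinity at least $1-C(W-W')^2$. In both cases the resulting bound on the total variation distance gives (7.2).

### 7.2. The upper bound

For $W<W_c$, Theorem 2.5 gives $p_{M^n}<e^{-\delta_0n}$ for all $n\ge2$. By (7.2), $p_{M^n}\le e^{-\delta_0n}$ also holds at $W_c$. Since $p_n$ is non-increasing, we obtain $p_n\le Cn^{-\delta}$ with $\delta=\delta_0/\log M$. ∎

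### 7.3. The lower bound

Let $\overline{\mathsf W}_x=1+\sum_y\mathsf W_{xy}$. For $r\ge0$, let $a(r)$ be the supremum of $\mathbb E[(\overline{\mathsf W}_xG_D(x,y))^{1/4}]$ over finite sets $D$ and points with $|x-y|\ge r$.

Let $u,v\in D$. By (3.3) and (3.5), $G_D(u,u)^{1/4}$ has a bounded mean given the weights and $\beta_{D\setminus\{u\}}$. Since $G_D(u,v)^2\le G_D(u,u)G_D(v,v)$,
$$\mathbb E\big[G_D(u,v)^{1/4}\mid\mathsf W,\beta_{D\setminus\{u,v\}}\big]\le C.\tag{7.3}$$
In particular $a(0)<\infty$.

Let $|x-y|\ge n+2$, $B=\Lambda(x,n)$ and $B^+=\Lambda(x,n+1)$. Split each path from $x$ to $y$ at its first exit from $B$ and at its last visit to $B^+$. This gives
$$G_D(x,y)\le\sum_{u,v\in B^+\setminus B}\Pi_{D\cap B}(x,u)\,G_D(u,v)\sum_{v'\sim v,\ v'\notin B^+}\overline{\mathsf W}_{v'}G_{D\setminus B^+}(v',y).$$
Multiply by $\overline{\mathsf W}_x$, take the power $1/4$ term by term, and apply (7.3). Then use $\Pi_{D\cap B}(x,u)\le\psi_B(x)$ and the independence of $\mathcal F_B$ and $\mathcal F_{D\setminus B^+}$. We obtain $a(r+n+2)\le\kappa\,a(r)$, where
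$$\kappa=Cn^{2(d-1)}\,\mathbb E[(\overline{\mathsf W}_0\psi_n)^{1/4}]\le C'\big((1+W)\,n^{8(d-1)}p_n\big)^{1/4}.$$
The last inequality follows from Hölder's inequality and (7.1) with $q=1/3$.

If the right side is less than $1$, then $a(r)$ decays exponentially. Since $\psi_N\le\sum_{|y|=N}G_{\Lambda_N}(0,y)\overline{\mathsf W}_y$, this forces $\psi_\infty=0$. By (7.2), the condition is open in $W$, so it cannot hold at $W_c$. Hence $p_n(W_c)\ge C^{-1}n^{-8(d-1)}$, and Theorem 2.1 is proved. ∎

### 7.4. The corollaries

*Proof of Corollary 2.2.* The moment bounds follow from (7.1), and the symmetry between $q$ and $1-q$ from (3.6). The maximal inequality for the supermartingale $\psi_m^{1/2}$ gives
$$\mathbb P\Big(\sup_{m\ge n}\psi_m\ge(2n)^{-\delta/3}\Big)\le Cn^{-\delta/3}.$$
Apply the Borel–Cantelli lemma along powers of two. ∎

*Proof of Corollary 2.3.* Let $w_n=w(\{0\},\Lambda_n^c)$, computed in $\Lambda_{n+1}$. By (3.6), $p_n\asymp\mathbb E[\sqrt{w_n}\wedge1]$. Hence $cp_n^2\le\mathbb E[w_n\wedge1]\le Cp_n$.

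For point 1, take the root $\{0\}$ in $\Lambda_{n+1}$, and put $\mathcal C=\mathcal C(\{0\},\Lambda_n^c)$ and $c_0=\sum_yc_{0y}$. Then $\pi_n=\mathbb E[\mathcal C/c_0]$. By Lemma 4.1 with $t=1$, $\mathbb E[\mathcal C\wedge1]\asymp\mathbb E[w_n\wedge1]$. We have $\mathbb E[c_0]=2dW$. Lemmas 4.1 and 4.3, applied with $S=\{0\}^c$, give $\mathbb P(c_0<s)\le Cs^{dW}$ for $s\le1$. Finally, for $s\le1\le s'$,
$$\frac{\mathcal C}{c_0}\le\frac{\mathcal C\wedge1}s+\mathbf 1_{c_0<s},\qquad\mathcal C\wedge1\le s'\,\frac{\mathcal C}{c_0}+\mathbf 1_{c_0>s'}.$$
Take expectations, optimize over $s$ and $s'$, and use Theorem 2.1.

For point 2, we may assume $|x|\ge2$. Given $w=w_\Gamma(\{0\},\{x\})$, the law of $e^{u_x}$ is $\mathrm{IG}(1,w)$. By (3.6), $\mathbb E[e^{u_x}\wedge1]\asymp\mathbb E[1-e^{-\sqrt w}]$. The function $e^{-\sqrt w}$ is a mixture of the functions $e^{-tw}$. By Lemma 4.2, the last expectation therefore does not decrease when $w$ is replaced by $w_{|x|-1}$. So it is at most $Cp_{|x|-1}$. ∎

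*Proof of Corollary 2.4.* By Theorem 2.1 and (7.2),
$$p_n(W)\le Cn^{-\delta}+Cn^{d/2}(W-W_c).$$
Choosing $n=\lceil(W-W_c)^{-2/(2\delta+d)}\rceil$ gives $p_n(W)\le C(W-W_c)^\alpha$. Conclude with $\mathbb E[\psi_\infty\wedge1]\le2p_n$ and (7.1). ∎

## References

[ACK14] O. Angel, N. Crawford, G. Kozma. Localization for linearly edge reinforced random walks. *Duke Math. J.* 163 (2014).

[ASFH01] M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark. Finite-volume fractional-moment criteria for Anderson localization. *Comm. Math. Phys.* 224 (2001).

[BLPS25] Q. Berger, A. Legrand, R. Poudevigne-Auboiron, C. Sabot. A random polymer approach to the weak disorder phase of the vertex reinforced jump process. arXiv:2503.10209.

[BR26] A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

[CZ21] A. Collevecchio, X. Zeng. A note on recurrence of the vertex reinforced jump process and fractional moments localization. arXiv:1804.02739.

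[DFZ92] W. Drunk, D. Fuchs, M. R. Zirnbauer. Migdal–Kadanoff renormalization of a nonlinear supervector model with hyperbolic symmetry. *Ann. Physik* 1 (1992).

[DS10] M. Disertori, T. Spencer. Anderson localization for a supersymmetric sigma model. *Comm. Math. Phys.* 300 (2010).

[DST15] M. Disertori, C. Sabot, P. Tarrès. Transience of edge-reinforced random walk. *Comm. Math. Phys.* 339 (2015).

[DSZ10] M. Disertori, T. Spencer, M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. *Comm. Math. Phys.* 300 (2010).

[EM08] F. Evers, A. D. Mirlin. Anderson transitions. *Rev. Mod. Phys.* 80 (2008).

[G26] J.-B. Gouéré. On the proof of the Kozma–Nitzan conjecture. arXiv:2610.30063.

[GM90] G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).

[I26] Polynomial one-arm decay for the critical Ising model in dimension three. arXiv:2612.12311.

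[JL24] S. Junk, H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

[KN24] G. Kozma, S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[KP21] G. Kozma, R. Peled. Power-law decay of weights and recurrence of the two-dimensional VRJP. *Electron. J. Probab.* 26 (2021).

[LW20] G. Letac, J. Wesołowski. Multivariate reciprocal inverse Gaussian distributions from the Sabot–Tarrès–Zeng integral. *J. Multivariate Anal.* 175 (2020).

[P24] R. Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. *J. Eur. Math. Soc.* 26 (2024).

[R22] V. Rapenne. About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\mathbb Z^d$. arXiv:2207.12683.

[S21] C. Sabot. Polynomial localization of the 2D-vertex reinforced jump process. *Electron. Commun. Probab.* 26 (2021).

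[S26] C. Sabot. On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential. arXiv:2611.27863.

[ST15] C. Sabot, P. Tarrès. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. *J. Eur. Math. Soc.* 17 (2015).

[STZ17] C. Sabot, P. Tarrès, X. Zeng. The vertex reinforced jump process and a random Schrödinger operator on finite graphs. *Ann. Probab.* 45 (2017).

[SZ19] C. Sabot, X. Zeng. A random Schrödinger operator associated with the vertex reinforced jump process on infinite graphs. *J. Amer. Math. Soc.* 32 (2019).
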